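\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsmath,amsthm,esint,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{openproblem}{Open problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gap}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title{Linear growth of the critical Sobolev energy of families of maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Min-max width; conformal energy; gap potential; homology of mapping spaces; quantitative homotopy theory}

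\begin{document}

\begin{abstract}
Every $k$--parameter family of maps from a closed manifold $M$ of dimension $m\ge2$ to a closed simply connected manifold $N$ is deformed into a family whose conformal energy $\int_M|Df|^m$ is at most $Ck+C'$. The slope $C$ depends only on $m$ and $N$, and $C'$ depends only on $M$, $N$ and the homotopy class of the maps. When $M$ is orientable, every homotopy class is shown to contain $k$--parameter families that cannot be deformed below the level $ck-C'$, even when the energy is replaced by a gap potential. The same linear law thus holds in all the critical Sobolev spaces $W^{s,m/s}$. It extends to every dimension Gromov's linear law for the length on loop spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Estimates on homotopy classes}
Let $M$ and $N$ be closed connected Riemannian manifolds of positive dimension, and let $m=\dim M$. The \emph{critical Sobolev energies} of a map $f:M\to N$ are
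\[
 \En^{1,m}(f)=\int_M|Df|^m,\qquad
 \En^{s,m/s}(f)=\iint_{M\times M}\frac{d(f(x),f(y))^{m/s}}{d(x,y)^{2m}}\,dx\,dy\quad(0<s<1),
\]
and its \emph{gap potential} with threshold $\varepsilon>0$ is
\[
 \Gap_\varepsilon(f)=\iint_{d(f(x),f(y))>\varepsilon}\frac{dx\,dy}{d(x,y)^{2m}}.
\]
These quantities are invariant under scaling and give no modulus of continuity. They nevertheless restrict the topology of $f$. They bound the degree of maps between spheres \cite{BBM,BBN}, and the Hopf invariant is bounded by a power of $\En^{s,m/s}$ when $s=1$ \cite{Ri} and when $s$ is close to $1$ \cite{SVS}. For general targets, a bound on $\En^{1,m}$ splits a homotopy class into boundedly many bubbles \cite{DK}. Jean \textsc{Van Schaftingen} has proved that a bound on the gap potential suffices, and that the number of bubbles is at most linear in this bound \cite{VS}.

All these results concern the connected components of the space $\mathcal C(M,N)$ of continuous maps. Morse theory and the min-max constructions of harmonic and $m$--harmonic maps \cite{SU,CM,DL} involve its entire homotopy type. One would therefore like to know at which energy the $k$--dimensional topology of $\mathcal C(M,N)$ appears.

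\subsection{Estimates on families of loops}
When $M=\Sp^1$ and $N$ is simply connected, the answer is a theorem of Mikhael \textsc{Gromov} \cite{Gr1}, \cite[theorem 7.3]{Gr2}: the length needed to carry the homology of the loop space up to degree $k$ grows linearly with $k$. Alexander \textsc{Nabutovsky} and Regina \textsc{Rotman} have given effective versions of the upper bound \cite{NR}.

Gromov has asked for a similar description of spaces of maps with higher-dimensional domains \cite{Gr3}, \cite[7.20]{Gr2}. Jonathan \textsc{Block}, Fedor \textsc{Manin} and Shmuel \textsc{Weinberger} have studied this problem for the Lipschitz constant, one degree at a time. They point out that, beyond loop spaces, they have no method for the growth with respect to the degree \cite[\S1.2]{BMW}.

Both halves of Gromov's argument meet an obstacle when $m\ge2$. The upper bound collapses the $1$--skeleton of the target, and its direct analogue requires $N$ to be $m$--connected. The lower bound approximates sublevel sets by finite-dimensional spaces. But when $m\ge2$, bubbles can be joined along arbitrary paths at a negligible cost \cite[theorem 1.2]{VS}.

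\subsection{Estimates on families of critical Sobolev maps}
We show that the linear law holds in every dimension for the critical energies.

\begin{definition}[Width of a family]
A \emph{$k$--parameter family} is a continuous map $G:P\times M\to N$, where $P$ is a finite simplicial complex of dimension at most $k$. It \emph{lies in} a homotopy class $\Hc\subset\mathcal C(M,N)$ if $G_q=G(q,\cdot)\in\Hc$ for every $q\in P$. Its \emph{width} for an energy $\En$ is
\[
 \inf\Bigl\{\sup_{q\in P}\En(G'_q)\ \Big|\ G'\text{ is homotopic to }G\Bigr\}.
\]
We denote by $\Lambda_\En(k,\Hc)$ the supremum of the widths of all $k$--parameter families in $\Hc$.
\end{definition}

\begin{theorem}[Linear growth of widths]\label{thm_main}
Let $m\ge2$ and let $N$ be simply connected. Let $\En$ be either $\En^{s,m/s}$ with $0<s\le1$, or $\Gap_\varepsilon$ with $0<\varepsilon\le\varepsilon_0(m,N)$. There are constants $c,C>0$, depending only on $m$, on $N$ and on $s$ or $\varepsilon$, with the following property. For every orientable $M$ of dimension $m$ and every homotopy class $\Hc\subset\mathcal C(M,N)$, there exists $C'$ such that for every $k\in\mathbb N$,
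\[
 ck-C'\le\Lambda_\En(k,\Hc)\le Ck+C'.
\]
\end{theorem}

The slopes depend neither on the topology of the domain, nor on its metric, nor on the homotopy class. Each inequality is proved for the energy for which it is strongest.

\begin{theorem}[Upper bound for the conformal energy]\label{thm_upper}
Let $m\ge2$ and let $N$ be simply connected. There are constants $C=C(m,N)$ and $C_M=C(M,N)$ such that every $k$--parameter family lying in the homotopy class of an $L$--Lipschitz map is homotopic to a family $G'$, continuous from $P$ to $\mathcal C^\infty(M,N)$, with
\[
 \sup_{q\in P}\int_M|DG'_q|^m\le Ck+C_M(1+L^m).
\]
\end{theorem}

Here $M$ need not be orientable. Every homology class of degree $k$ is carried by a $k$--dimensional complex. Hence the maps of energy at most $Ck+C_M(1+L^m)$ carry all the homology of $\Hc$ up to degree $k$, with any coefficients. For $1\le p\le m$, H\"older's inequality bounds the widths for $\int_M|Df|^p$ by $O(k^{p/m})$. For the Dirichlet energy this is Weyl's exponent $2/m$, and Theorem~\ref{thm_upper} can be viewed as a nonlinear counterpart of Korevaar's eigenvalue bounds \cite{Ko}.

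\begin{theorem}[Lower bound for the gap potential]\label{thm_lower}
Let $m\ge2$ and let $N$ be simply connected. There are $\varepsilon_0>0$ and $c>0$, depending only on $m$ and $N$, such that if $M$ is orientable and $\Hc$ is a homotopy class, then $\Lambda_{\Gap_{\varepsilon_0}}(k,\Hc)\ge ck$ for every large enough $k$.
\end{theorem}

Unlike the lower bound for loops, Theorem~\ref{thm_lower} is not a statement about every nonzero homology class. It applies even when the rational homology of $\Hc$ is finite-dimensional, as for maps from $\Sp^3$ to $\Sp^2$. The families are then detected by torsion at a prime comparable to $k$.

\medskip
To prove Theorem~\ref{thm_upper}, we let the parameter depend on the point of the domain: $G(q,x)$ is replaced by $G(\theta_q(x),x)$. The map $\theta_q:M\to P$ is built from a space-filling curve and has energy $O(k)$. Outside a set of arbitrarily small measure, it takes its values in a skeleton of $P$ whose dimension depends only on $m$. It then remains to control the family near this skeleton. This is a problem in bounded dimension, which we solve with Manin's shadowing principle \cite{Ma}.

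The proof of Theorem~\ref{thm_lower} starts, as in \cite{BBM,BBN,VS}, from the extension by averages to $M\times(0,1]$. This extension stays near $N$ outside a number of cells that is linear in the gap potential. We show that the necks joining these cells become invisible after a lifting to a torus bundle and a suspension. What remains of the family depends on a number of parameters that is linear in the gap potential.

Some open problems are collected in Section~\ref{sec_problems}.

\section{Comparison of energies and ordering of finite sets}

From now on $m\ge2$, and $N$ is simply connected and isometrically embedded in $\R^\nu$. The letters $c$ and $C$ denote positive constants that depend only on $m$ and $N$, and $C_M$ may also depend on $M$. None of them depends on $k$ or $P$.

The energies are invariant under scaling of $M$. We can thus assume that balls of radius at most $R_0$ are convex and that the exponential maps are $2$--bi-Lipschitz on them, where $R_0\ge10^6$ is a sufficiently large constant depending only on $m$. This changes Lipschitz constants by a factor $C_M$.

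The $r$--skeleton of a complex $P$ is denoted by $P^{(r)}$. Simplices carry the $\ell^1$ distance between barycentric coordinates. A map into $N$ that is $C$--Lipschitz on each simplex is globally Lipschitz with a controlled constant. Indeed, $N$ is bounded, and two nearby points $q,q'$ can be joined through the normalization of their coordinatewise minimum.

The first inequality in the next lemma is due to Nguy\^en \cite{Ng}.

\begin{lemma}[Comparison of critical energies]\label{lem_compare}
For every $f\in\mathcal C(M,N)$, $\varepsilon>0$ and $s\in(0,1)$,
\[
 \Gap_\varepsilon(f)\le C\varepsilon^{-m}\En^{1,m}(f)+C_M,\qquad
 \varepsilon^{m/s}\Gap_\varepsilon(f)\le\En^{s,m/s}(f)\le C(s,m,N)\bigl(\En^{1,m}(f)+C_M\bigr).
\]
\end{lemma}

\begin{proof}
Let $f\in W^{1,m}$ and let $g$ be the local maximal function of $|Df|$, so that $\|g\|_{L^m}\le C\|Df\|_{L^m}$. For almost all $x,y$ with $d(x,y)\le1$ and $g(x)\ge g(y)$, we have $d(f(x),f(y))\le Cg(x)\,d(x,y)$. Such a pair contributes to $\Gap_\varepsilon$ only if $d(x,y)\ge\varepsilon/(Cg(x))$. Integrating in $y$ and then in $x$ gives the first inequality, the pairs at distance larger than $1$ contributing at most $C_M$. The second inequality is immediate. The third follows from the first, since $\En^{s,p}(f)=p\int_0^{\diam N}\varepsilon^{p-1}\Gap_\varepsilon(f)\,d\varepsilon$ for $p=m/s>m$.
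\end{proof}

Both of our counting arguments use the classical farthest-point ordering (see \cite{Go}).

\begin{lemma}[Ordering of a finite set]\label{lem_order}
For every finite nonempty set $A\subset M$ there is a function $\beta:A\to(0,+\infty]$ such that for every $\rho>0$, distinct points of $\{\beta\ge\rho\}$ are at distance at least $\rho$, and every point of $A$ is at distance less than $\rho$ from $\{\beta\ge\rho\}$.
\end{lemma}

\begin{proof}
Choose any $a_1\in A$ and set $\beta(a_1)=+\infty$. Let $a_{n+1}$ be a point of $A$ farthest from $\{a_1,\dots,a_n\}$, and let $\beta(a_{n+1})$ be its distance to this set. The sequence $\beta(a_n)$ is nonincreasing, and both properties follow.
\end{proof}

\section{Upper bound on the widths}

\subsection{Spreading a parameter over the domain}

\begin{proposition}[Spreading with linear energy]\label{prop_spread}
There is an integer $r=r(m)$ with the following property. For every finite complex $P$ of dimension at most $k$ and every $\eta>0$, there is a continuous map $\theta:P\times M\to P$ such that the maps $\theta_q=\theta(q,\cdot)$ are Lipschitz uniformly in $q$, and for every $q\in P$,
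\begin{enumerate}[(i)]
\item $\theta_q$ takes its values in the smallest closed simplex containing $q$,
\item $\int_M|D\theta_q|^m\le Ck+C_M$,
\item the set $\{x\in M\mid\theta_q(x)\notin P^{(r)}\}$ has measure at most $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof the constants do not depend on $N$.

\emph{Cutting the domain.}
Cover $M$ by $n\le C_M$ images of $[0,1]^m$ under $2$--bi-Lipschitz maps, with multiplicity at most $C$. There is a measure-preserving surjection $[0,1]\to[0,1]^m$ that is H\"older continuous with exponent $1/m$ \cite{Mi}. By composition we obtain curves $h_l:[l-1,l]\to M$, $1\le l\le n$, that fill these cubes.

Order the vertices $v$ of $P$. Given $q\in P$ with barycentric coordinates $q_v$, divide $[0,n]$ into consecutive closed intervals $I_v$ of lengths $nq_v$. For each pair $\alpha=(v,l)$, let $I_\alpha$ be the image of $I_v$ under the nearest point projection onto $[l-1,l]$, and set
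\[
 v_\alpha=v,\qquad \ell_\alpha=|I_\alpha|^{1/m},\qquad R_\alpha=h_l(I_\alpha),\qquad d_\alpha=\dist(\cdot,R_\alpha).
\]
Let $A\subset M$ consist of the images under $h_l$ of the endpoints of $I_\alpha$, for all $\alpha=(v,l)$. The sets $R_\alpha$ and $A$ depend continuously on $q$ in the Hausdorff distance.

We call $\alpha$ a \emph{piece} when $\ell_\alpha>0$. There are at most $k+n$ pieces, and $\#A\le2(k+n)$. The sets $R_\alpha$ of the pieces cover $M$. Each of them meets $A$ and has diameter at most $C\ell_\alpha$. Moreover, if $K$ is a constant depending only on $m$, then for all $x\in M$ and $\rho>0$,
\begin{equation}\label{eq_packing}
 \#\{\alpha\mid\ell_\alpha\ge\rho\text{ and }d_\alpha(x)\le K\rho\}\le C.
\end{equation}
Indeed, each of these $I_\alpha$ contains an interval of length $\rho^m$ that is mapped into $B(x,(K+C)\rho)$. These intervals do not overlap, and the preimages of the ball have total measure at most $C\rho^m$.

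\emph{Definition of $\theta$.}
Let $\chi(s)=\min(1,(2-s)_+)$. Fix $\delta>0$ and set $\rho(x)=\max(\delta,\dist(x,A))$. We define $\phi_\alpha=0$ if $\ell_\alpha\le\delta$, and otherwise
\[
 \phi_\alpha=\Bigl(1-\chi\Bigl(\frac{\ell_\alpha}{\delta}\Bigr)\Bigr)\,\chi\Bigl(\frac{d_\alpha}{\ell_\alpha}\Bigr)\,\chi\Bigl(\frac{d_\alpha}{4\rho}\Bigr).
\]
These functions are continuous in $(q,x)$ and $(C/\delta)$--Lipschitz in $x$. If $\phi_\alpha(x)\ne0$, then $\delta\le\ell_\alpha$ and $d_\alpha(x)\le2\ell_\alpha$, so that $\rho(x)\le C\ell_\alpha$; we also have $d_\alpha(x)\le8\rho(x)$. By \eqref{eq_packing}, there is $r=r(m)$ such that at most $r+1$ of the functions $\phi_\alpha$ are nonzero at any point. With $\sigma=\sum_\alpha\phi_\alpha$, we set
\[
 \theta_q=\frac{\sum_\alpha\phi_\alpha v_\alpha+(1-\sigma)_+\,q}{\max(1,\sigma)}.
\]
Assertion (i) holds because $\phi_\alpha=0$ when $q_{v_\alpha}=0$. If $\ell_\alpha\ge2\delta$, then $\sigma\ge1$ on $R_\alpha$, and thus $\theta_q(R_\alpha)\subset P^{(r)}$. The other pieces cover a set of measure at most $C(k+n)\delta^m$. This gives (iii) when $\delta$ is small.

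\emph{Estimate of the energy.}
By the bound on the multiplicity, $|D\theta_q|^m\le C\sum_\alpha|D\phi_\alpha|^m$ almost everywhere. The derivative of the factor $\chi(d_\alpha/\ell_\alpha)$ is bounded by $1/\ell_\alpha$ and is supported in a set of measure at most $C\ell_\alpha^m$. Hence
\[
 \int_M|D\phi_\alpha|^m\le C+C\int_{T_\alpha}\rho^{-m},\qquad
 T_\alpha=\{4\rho\le d_\alpha\le\min(8\rho,2\ell_\alpha)\}.
\]
Let $\beta$ be given by Lemma~\ref{lem_order} for $A$. We say that a piece $\alpha$ and a point $a\in A$ are \emph{linked} if
\[
 0<d_\alpha(a)\le10\min(\beta(a),\ell_\alpha).
\]
For $x\in T_\alpha$, there is $a\in A$ with $\beta(a)\ge\rho(x)$ and $d(x,a)\le2\rho(x)$. Then $2\rho(x)\le d_\alpha(a)\le10\rho(x)$. It follows that $\alpha$ and $a$ are linked, that $x\in\bar B(a,d_\alpha(a))$, and that $\rho(x)\ge d_\alpha(a)/10$. Therefore $\int_{T_\alpha}\rho^{-m}$ is at most $C$ times the number of points linked to $\alpha$.

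By \eqref{eq_packing}, a given point $a$ is linked to at most $C$ pieces with $\ell_\alpha\ge\beta(a)$. A given piece $\alpha$ is linked to at most $C$ points with $\beta(a)>\ell_\alpha$, since these points are $\ell_\alpha$--separated and lie in a ball of radius $C\ell_\alpha$. There are thus at most $C(k+n)$ linked pairs. This proves (ii), with constants independent of $\delta$.
\end{proof}

\subsection{Families with short tracks}
Our second tool prepares the family for the composition with $\theta$.

\begin{proposition}[Control of a family near a skeleton]\label{prop_tracks}
Let $r$ be given by Proposition~\ref{prop_spread}, and let $G:P\times M\to N$ lie in the homotopy class of an $L$--Lipschitz map. After a subdivision of $P$, the family $G$ is homotopic to a Lipschitz map $\hat G:P\times M\to N$ such that
\begin{enumerate}[(i)]
\item for every $x\in M$, the map $\hat G(\cdot,x)$ is $C$--Lipschitz on each simplex of $P$,
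\item for every $q\in P^{(r)}$, the map $\hat G_q$ is $C_M(1+L)$--Lipschitz.
\end{enumerate}
\end{proposition}

We fix a real minimal model $\mu:\bigwedge V\to\Omega^*(N)$ \cite{Su,FHT} and a norm on each $V^n$. Since $N$ is simply connected, the generators have degree at least $2$, and $dV^n\subset\bigwedge V^{<n}$. A \emph{homotopy} between morphisms $\bigwedge V\to\Omega^*(X)$ is a morphism to $\Omega^*(X)\otimes\bigwedge(t,dt)$, that is, to the forms on $X\times[0,1]$ that are polynomial in $t$. Homotopy is an equivalence relation \cite[proposition 12.7]{FHT}. On a simplicial complex, we use forms that are smooth on each simplex.

We need the following case of the shadowing principle \cite[theorem 4.1]{Ma} (see also \cite[theorem 6.2]{BMW} and \cite[theorem 3.15]{Ha}).

\begin{theorem}[Manin]\label{thm_manin}
For all $n$ and $L_1$, there is $L_2$, depending only on $n$, $L_1$, $N$ and the normed model, with the following property. Let $(X,X_0)$ be a finite simplicial pair of dimension at most $n$. Let $g_0:X\to N$ be smooth on each simplex and $L_1$--Lipschitz on $X_0$. Assume that $g_0^*\mu$ is homotopic, through a homotopy that is constant on $X_0$, to a morphism $\varphi$ such that $\|\varphi(v)\|_\infty\le L_1|v|$ for every generator $v$. Then $g_0$ is homotopic relative to $X_0$ to an $L_2$--Lipschitz map.
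\end{theorem}

It is essential for us that $L_2$ depends on $X$ only through its dimension. The required morphism will come from the next lemma, which uses Sullivan's description of deformations of morphisms by derivations \cite{Su}.

\begin{lemma}[Making a morphism constant on the fibres]\label{lem_fibres}
Let $U$ be a connected open subset of a Euclidean space and let $q_0\in U$. Every morphism $\varphi:\bigwedge V\to\Omega^*(U\times M)$ is homotopic to a morphism whose restriction to each fibre $\{q\}\times M$ equals the restriction $\bar\varphi$ of $\varphi$ to $\{q_0\}\times M$.
\end{lemma}

\begin{proof}
Write $\varphi_q$ for the restriction of $\varphi$ to $\{q\}\times M$. We assume that $\varphi_q=\bar\varphi$ on $V^{<n}$ for every $q$, and we achieve the same on $V^{\le n}$ without changing $\varphi_{q_0}$. This suffices, since forms of degree larger than $m$ vanish on the fibres.

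Call a $\bar\varphi$--derivation $\xi:\bigwedge V^{<n}\to\Omega^*(M)$ of degree $-1$ \emph{closed} if $d\xi+\xi d=0$. For such $\xi$ and for $v\in V^n$, the form $\xi(dv)$ is closed. The maps $v\mapsto[\xi(dv)]$ form a linear subspace $S$ of the finite-dimensional space $\operatorname{Hom}(V^n,H^n(M;\R))$.

For $v\in V^n$, the form $\varphi_q(v)-\bar\varphi(v)$ is closed, which defines $e(q)\in\operatorname{Hom}(V^n,H^n(M;\R))$. Let $w$ be a constant vector field on $U$, and let $\xi$ be the restriction to $\{q\}\times M$ of the contraction $\iota_w\varphi$. Cartan's formula gives $\partial_w\varphi_q=d\xi+\xi d$. On $V^{<n}$ this says that $\xi$ is closed, and on $V^n$ it then shows that $\partial_we(q)\in S$. Since $e(q_0)=0$, we have $e(q)\in S$ for every $q\in U$.

We choose closed derivations $\xi_q$, depending linearly on $e(q)$, such that $[\xi_q(dv)]=-e(q)(v)$. We extend them to $V^n$ by letting $\xi_q(v)$ be the coexact primitive of $\bar\varphi(v)-\varphi_q(v)-\xi_q(dv)$, and to $V^{>n}$ by $0$. Then $\xi_q$ is smooth in $q$, it vanishes at $q_0$, and
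\begin{equation}\label{eq_xi}
 d\xi_q+\xi_qd=\bar\varphi-\varphi_q\quad\text{on }V^{\le n}.
\end{equation}
We regard $q\mapsto\xi_q(v)$ as a form $\xi(v)$ on $U\times M$, and solve
\[
 \varphi^0=\varphi,\qquad\partial_t\varphi^t(v)=d\xi(v)+\xi^t(dv),
\]
where $\varphi^t$ is multiplicative and $\xi^t$ is the $\varphi^t$--derivation that equals $\xi$ on $V$. This system is triangular, so it has a unique solution, which is polynomial in $t$. By induction on the degree, $\partial_t(d\varphi^t(v)-\varphi^t(dv))=0$. Thus $\varphi^t+dt\wedge\xi^t$ is a homotopy. By \eqref{eq_xi} and uniqueness, $\varphi^t_q=(1-t)\varphi_q+t\bar\varphi$ on $V^{\le n}$, and $\varphi^t_{q_0}=\bar\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_tracks}]
We can assume that $P$ is connected and linearly embedded in a Euclidean space. Let $U$ be a connected open neighbourhood that retracts onto $P$. After a homotopy, $G$ extends to a smooth map on $U\times M$, and $f=G_{q_0}$ is $C_M(1+L)$--Lipschitz for some $q_0\in P$. Lemma~\ref{lem_fibres} gives a homotopy $\Phi$ from $G^*\mu$ to a morphism $\varphi$ whose restriction to each fibre is $f^*\mu$.

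\emph{A cylinder with a fine end and a coarse end.}
By edgewise subdivision \cite{EG} of a smooth triangulation of $M$, we obtain a triangulation $M_1$ such that $f$ is $1$--Lipschitz on each simplex of $M_1$, while the identity $M\to M_1$ is $C_M(1+L)$--Lipschitz. Let $M_2$ be a fine subdivision of $M_1$. Let $\kappa:M_2\to M_1$ be a simplicial map that sends each vertex to a vertex of the smallest simplex of $M_1$ containing it.

We give $M_2\times[0,2]$ the usual product triangulation, with vertices at heights $0$, $1$ and $2$. Let $K$ be the abstract simplicial complex obtained from $M_2\times[0,2]$ and $M_1$ by identifying each vertex $(x,2)$ with $\kappa(x)$. Let $\varpi:M_2\times[0,2]\to K$ be the resulting simplicial map. We define
\[
 (\pi,\tau):K\to M\times[0,1]
\]
to be the identity on $M_2\times[0,1]$, to be $x\mapsto(x,1)$ on $M_1$, and to be affine on each simplex. This is possible because $\pi$ sends the vertices of any simplex of $K$ into a single simplex of $M_1$. In particular $\pi:K\to M_1$ is $1$--Lipschitz on simplices, whatever $M_2$ is.

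\emph{Application of the shadowing principle.}
We subdivide $P$ finely, and set
\[
 X=P^{(r)}\times K,\qquad X_0=P^{(r)}\times M_2\times\{0\},
\]
\[
 g_0=G\circ(\id\times\pi),\qquad\varphi_X=(\id\times(\pi,\tau))^*\Phi.
\]
The product triangulation of $X$ has dimension at most $r+m+1$, so its metric is comparable to the product metric. Replacing $\tau$ by $s\tau$, with $s\in[0,1]$, gives a homotopy from $g_0^*\mu$ to $\varphi_X$. This homotopy is constant on $X_0$.

Let $v$ be a generator of norm $1$ and of degree at most $r+m+1$. Since $\deg v\ge2$, each component of $\Phi(v)$ involves a direction of $P$ or of $M$. Hence $\varphi_X(v)$ tends to $0$ uniformly on $P^{(r)}\times M_2\times[0,1]$ as the meshes of $P$ and $M_2$ tend to $0$. On the rest of $X$ we have $\tau=1$. There $\varphi_X(v)$ is the sum of $(f\circ\pi)^*\mu(v)$, which is bounded by $C$, and of components involving a direction of $P$, which tend to $0$ with the mesh of $P$.

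We fix the subdivisions so fine that $\|\varphi_X(v)\|_\infty\le C$, that $g_0$ is $1$--Lipschitz on the simplices of $X_0$, and that each $G(\cdot,x)$ is $1$--Lipschitz on all the simplices of $P$. By Theorem~\ref{thm_manin}, there is a $C$--Lipschitz map $g:X\to N$ that equals $G$ on $X_0$. We define $H:P^{(r)}\times M\times[0,3]\to N$ by
\[
 H(q,x,t)=\begin{cases}
 g\bigl(q,\varpi(x,t)\bigr)&\text{if }t\le2,\\
 g\bigl(q,(3-t)\kappa(x)+(t-2)x\bigr)&\text{if }t\ge2,
 \end{cases}
\]
where the segment is taken in $M_1\subset K$. The map $H$ is Lipschitz, and $H(q,x,0)=G(q,x)$. For each fixed $x$, it is $C$--Lipschitz in $(q,t)$. Each map $H(q,\cdot,3)$ is $C_M(1+L)$--Lipschitz.

\emph{Extension to $P$.}
For $q\in P$, let $s(q)$ be its $(r+2)$--th largest barycentric coordinate, which is $0$ when $q\in P^{(r)}$. Set
\[
 \tilde q_v=(q_v-s(q))_+,\qquad w(q)=\sum_v\tilde q_v.
\]
At most $r+1$ coordinates of $\tilde q$ are nonzero, so $q\mapsto\tilde q$ is $(4r+4)$--Lipschitz in $\ell^1$, whatever the dimension of $P$. Hence $R(q)=\tilde q/w(q)$ is $C$--Lipschitz on $\{w\ge\frac12\}$. The point $R(q)$ lies in $P^{(r)}$ and in every simplex containing $q$. We set
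\[
 \hat G(q,x)=\begin{cases}
 G(q,x)&\text{if }w\le\frac12,\\
 G\bigl((3-4w)q+(4w-2)R(q),x\bigr)&\text{if }\frac12\le w\le\frac34,\\
 H\bigl(R(q),x,12w-9\bigr)&\text{if }w\ge\frac34,
 \end{cases}
\]
with $w=w(q)$. Taking instead $w=\min(w(q),t)$, with $t\in[\frac12,1]$, gives a homotopy from $G$ to $\hat G$. Assertion (i) follows from the bounds on $G$, $R$ and $H$. Assertion (ii) holds because $w(q)=1$ and $R(q)=q$ on $P^{(r)}$.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm_upper}]
Let $\hat G$ be given by Proposition~\ref{prop_tracks}, and let $\hat L\ge1$ be a Lipschitz constant for it, on which we have no control. We apply Proposition~\ref{prop_spread} to the subdivided complex $P$ with $\eta=\hat L^{-m}$, and we set
\[
 G'(q,x)=\hat G(\theta_q(x),x).
\]
The segments from $q$ to $\theta_q(x)$ give a homotopy from $\hat G$ to $G'$. Almost everywhere on $M$,
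\[
 |DG'_q|\le C|D\theta_q|+C_M(1+L)+C\hat L\,\mathbf 1_{\{\theta_q\notin P^{(r)}\}}.
\]
Thus $\int_M|DG'_q|^m\le Ck+C_M(1+L^m)$.

The maps $G'_q$ are uniformly Lipschitz. We mollify them at a common small scale and project the result onto $N$. This gives a homotopic family that is continuous in $\mathcal C^\infty(M,N)$, and only changes the constants.
\end{proof}

\section{Families with a bounded gap potential}

\subsection{A stable cohomotopy class}
Let $Q\Sp^j=\varinjlim\Omega^n\Sp^{j+n}$, and let $\pi^j_s(X)=[X,Q\Sp^j]$ denote stable cohomotopy. It is a cohomology theory. By Serre's finiteness theorem \cite{Se}, $\pi^j_s(X)\otimes\Q=H^j(X;\Q)$ for finite complexes.

Let $b$ be the second Betti number of $N$ and let $T=\R^b/\Z^b$. Let $\tilde N\to N$ be the principal $T$--bundle whose Chern classes form a basis of $H^2(N;\Z)$. Then $\tilde N$ is a closed simply connected manifold, and $\pi_2(\tilde N)$ is finite. Let $j$ be the least positive degree such that $H_j(\tilde N;\Q)\ne0$. We have $j\ge3$. By the rational Hurewicz theorem, some map $\gamma:\Sp^j\to\tilde N$ is nonzero in rational homology.

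Given a homotopy class $\Hc$, we fix a smooth map $f\in\Hc$ that is constant on a closed ball $\mathbb B\subset M$. Let $E\to M\times N$ be the principal $T$--bundle whose fibre at $(x,y)$ consists of the equivariant maps $\tilde N_{f(x)}\to\tilde N_y$. A \emph{lift} of a family $G$ is a continuous map $\tilde G:P\times M\to E$ such that $\tilde G(q,x)$ lies over $(x,G(q,x))$. The map $f$ has a tautological lift $\tilde f$. The projection $E\to M$ is a bundle with fibre $\tilde N$, and $\tilde f$ is a section of it. We view $\gamma$ as a map into a fibre.

We also fix a point $o\in M$, and set $U_1=M\setminus\{o\}$ and $U_2=B(o,2000)$. Each $U_\kappa$ carries a smooth unit vector field $X_\kappa$. Finally, we set $\hat T=T$ if $m=2$, and $\hat T=\R^b$ if $m\ge3$. The group $\hat T$ acts on $E$ through $T$.

\begin{lemma}[A class that is invariant up to homotopy]\label{lem_class}
There exist a compact smooth domain $Z$ in a Euclidean space, a class $\zeta\in\pi^j_s(Z)$ and a smooth map $\psi:E\to Z$ such that
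\begin{enumerate}[(i)]
\item $(\psi\circ\gamma)^*\zeta$ has nonzero degree,
\item for $\kappa\in\{1,2\}$, there is a smooth map $\Psi_\kappa:\hat T\times E|_{U_\kappa}\times[0,1]\to Z$ with $\Psi_\kappa(\vartheta,y,0)=\psi(y)$ and $\Psi_\kappa(\vartheta,y,1)=\psi(y\cdot\vartheta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $E\to M$ has a connected structure group and a section, and its fibre is rationally $(j-1)$--connected. In its spectral sequence, the only possible differential on $H^j(\tilde N;\Q)$ takes its values in $H^{j+1}(M;\Q)$, and it vanishes because of the section. There is thus $\omega\in H^j(E;\Q)$ with $\gamma^*\omega\ne0$. A nonzero multiple of $\omega$ comes from a class $\omega_s\in\pi^j_s(E)$.

Assume that $m=2$. Then $U_\kappa$ has the homotopy type of a finite graph. Hence $E|_{U_\kappa}$ is equivariantly isomorphic to $U_\kappa\times\tilde N$, and $\omega$ is there pulled back from $\tilde N$. We have $H^j(T\times\tilde N;\Q)=H^j(T;\Q)\oplus H^j(\tilde N;\Q)$. The pullbacks of $\omega$ by the action and by the projection therefore differ by the restriction of $\omega$ to an orbit. This restriction vanishes: since the Chern classes are independent, the differential $d_2$ of $\tilde N\to N$ is injective on $H^j(T;\Q)$. The two pullbacks of $\omega_s$ to $T\times E|_{U_\kappa}$ thus differ by a torsion class. We replace $\omega_s$ by a nonzero multiple for which they coincide.

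For any $m$, the space $Q\Sp^j$ is simply connected and of finite type. It therefore receives a $(\dim E+b+2)$--connected map $\zeta$ from a finite complex, which we thicken into a domain $Z$. Then $\omega_s=\psi^*\zeta$ for a smooth map $\psi$ into the interior of $Z$, and (i) holds. When $m=2$, the homotopies obtained above lift to $Z$ and can be smoothed, which gives (ii). When $m\ge3$, we take $\Psi_\kappa(\vartheta,y,s)=\psi(y\cdot(s\vartheta))$.
\end{proof}

\subsection{Estimate of the dimension}
The next proposition is the counterpart for families of the linear bound on the number of bubbles in \cite{VS}.

\begin{proposition}[Dimension controlled by the gap potential]\label{prop_dim}
There is $\varepsilon_0=\varepsilon_0(m,N)>0$ with the following property. Let $G:P\times M\to N$ be a family with a lift $\tilde G$, such that $\Gap_{\varepsilon_0}(G_q)\le\lambda$ for every $q\in P$. Then there exist a finite complex $Y$ with
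\[
 \dim Y\le C\lambda+C_M
\]
and a map $\pi:P\to Y$ such that $(\psi\circ\tilde G)^*\zeta$ is the pullback by $\pi\times\id$ of a class in $\pi^j_s(Y\times M)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Extension.}
For each $t\in\{1,\frac12,\frac14,\dots\}$, we choose a maximal $t$--separated subset of $M$. This gives points $z_i=(x_i,t_i)$, and we set $B_i=B(x_i,10^4t_i)$. Given a small $\eta=\eta(m,N)$, we say that $i$ is \emph{bad} at $q$ if
\[
 \fint_{B_i}\fint_{B_i}|G_q(x)-G_q(y)|\,dx\,dy\ge\eta.
\]
Take $\varepsilon_0=\eta/2$. If $i$ is bad, the pairs in $B_i\times B_i$ with $d(G_q(x),G_q(y))>\varepsilon_0$ have measure at least $c\,t_i^{2m}$. Since $\sum_it_i^{-2m}\mathbf 1_{B_i\times B_i}(x,y)\le C\,d(x,y)^{-2m}$, at most $C\lambda$ indices are bad at any $q$.

By uniform continuity, there is a dyadic $t_*\le1$ such that no index with $t_i\le2t_*$ is ever bad. We fix a small dyadic $t_-\le t_*/32$, set $W=M\times[t_-,1]$, and keep the finitely many indices with $t_i\ge t_-$. We define the following subsets of $W$:
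\[
 V_i=W\cap\bigl(\bar B(x_i,2t_i)\times[\tfrac{t_i}2,2t_i]\bigr),\qquad
 V_i^+=W\cap\bigl(\bar B(x_i,5000t_i)\times[\tfrac{t_i}2,2t_i]\bigr).
\]
Let $(\phi_i)$ be a partition of unity on $W$ with $\phi_i$ supported in $V_i$, and set
\[
 F_i(q)=\fint_{B(x_i,t_i)}G_q,\qquad F(q,z)=\sum_i\phi_i(z)F_i(q).
\]
If $i$ is not bad at $q$, then $F(q,V_i^+)$ lies within distance $C\eta$ of a point of $N$. Let $\Pi$ be the nearest point projection onto $N$, and for $z=(x,t)$ set
\[
 u(q,z)=\bigl(x,\Pi(F(q,z))\bigr)\in M\times N.
\]
We choose $\eta$ so small that, when $i$ is not bad, $u$ is defined on $\{q\}\times V_i^+$ and its second component oscillates there by less than half the injectivity radius of $N$. We fix a connection on $E$. For $z,z'\in V_i^+$ we can then \emph{transport} the fibre over $u(q,z')$ to the fibre over $u(q,z)$ along the minimizing geodesic. This transport depends smoothly on its endpoints.

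\emph{Step 2. A lift given by local data.}
Set
\[
 A_q=\{o\}\cup\{x_i\mid i\text{ is bad at }q\}.
\]
Being bad is a closed condition, so $A_{q'}\subset A_q$ when $q'$ is near $q$. The following subsets of $P\times W$ are therefore open:
\begin{align*}
 \Omega&=\{(q,x,t)\mid t<t_*\text{ or }\dist(x,A_q)>4t\},\\
 \Omega'&=\{(q,x,t)\mid t<t_*/4\text{ or }\dist(x,A_q)>24t\}.
\end{align*}
If $i$ is bad at $q$, then $\{q\}\times V_i$ does not meet $\Omega$. Thus $u$ is defined on $\Omega$. If $(q,z)\in\Omega'$ and $z\in V_l$, then $\{q\}\times V_l\subset\Omega$.

The set $\Omega$ retracts by vertical deformation onto the bottom $P\times M\times\{t_-\}$. For $t_-$ small, $u$ is uniformly close there to the graph of $G$. Hence $u$ has a lift $\tilde u:\Omega\to E$ whose restriction to the bottom is homotopic to $\tilde G$.

When $\{q\}\times V_l\subset\Omega$ and $z\in V_l$, let $\sigma_l(q,z)$ be the transport of $\tilde u(q,z_l)$ to the fibre over $u(q,z)$. Since $V_l$ is contractible, $\sigma_l=\tilde u\cdot\xi_l$ for a unique continuous $\R^b$--valued function $\xi_l$ vanishing at $z_l$. On $\Omega'$ we define a new lift of $u$, homotopic to $\tilde u$, by $v=\tilde u\cdot\sum_l\phi_l\xi_l$. When $z\in V_i$, we have
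\begin{equation}\label{eq_v}
 v=\sigma_i\cdot\sum_l\phi_l\,(\xi_l-\xi_i),\qquad\text{where }\ \sigma_l=\sigma_i\cdot(\xi_l-\xi_i).
\end{equation}

\emph{Step 3. Free, thin and thick cells.}
At a parameter $q$, we say that the index $i$ is
\begin{itemize}
\item \emph{free} if $t_i\le t_*/16$ or $\dist(x_i,A_q)>100t_i$;
\item \emph{thin} if $t_i\ge t_*$, if $i$ is not bad, and if $A_q\cap\bar B_i$ is contained in $B(x_i,200t_i)$ and has diameter less than $t_i$ (it may be empty);
\item \emph{thick} if it is neither free nor thin, or if $t_i\ge\frac12$.
\end{itemize}
The first two conditions are open in $q$, and the third is closed. If $i$ is free, then $\{q\}\times V_i\subset\Omega'$.

We claim that at most $C\lambda+C_M$ indices are thick at any $q$. At most $C_M$ indices have $t_i\ge\frac12$, and at most $C\lambda$ are bad. At most $C\,\#A_q$ indices with $t_i<t_*$ are not free. For any other thick index, $A_q$ meets $\bar B(x_i,100t_i)$ and $i$ is not thin, so $A_q\cap\bar B_i$ has diameter at least $t_i$.

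Let $\beta$ be given by Lemma~\ref{lem_order} for $A_q$. For such an index $i$, the ball $B(x_i,Ct_i)$ contains two distinct points of $\{\beta\ge t_i/2\}$. The smaller of their two values of $\beta$ does not exceed their distance. There is thus $a\in A_q$ with
\[
 t_i/2\le\beta(a)\le Ct_i\qquad\text{and}\qquad d(a,x_i)\le Ct_i.
\]
Each $a\in A_q$ satisfies these conditions for at most $C$ indices. This proves the claim.

\emph{Step 4. A second lift on thin cells.}
Let $i$ be thin at $q$ and let $z=(x,t)\in V_i$. Each point of $A_q$ is at distance either less than $404t$ or more than $4999t$ from $x$. We set $\kappa=2$ if $o$ is in the first case, and $\kappa=1$ otherwise. Then $\kappa$ depends only on $z$, in a locally constant way, and $x\in U_\kappa$. Set
\[
 x^+=\exp_x\bigl(1000\,t\,X_\kappa(x)\bigr),\qquad z^+=(x^+,t).
\]
We have $z^+\in V_i^+$ and $\dist(x^+,A_q)>500t$, so that $(q,z^+)\in\Omega'$. Let $v'(q,z)$ be the transport of $v(q,z^+)$ to the fibre over $u(q,z)$.

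Suppose that $z$ also lies in $V_l$ for a free index $l$. Since $t_l\ge t_*/4$, we have $\dist(x,A_q)>49t$. We claim that on the set of such $(q,z)$,
\[
 v'=v\cdot\vartheta\quad\text{for a continuous $\hat T$--valued function }\vartheta.
\]
This is clear when $m=2$, so let $m\ge3$. Call a path from $x$ to $x^+$ \emph{admissible} if it lies in $B(x,1500t)$ and stays at distance more than $30t$ from $A_q$. Along such a path, we transport $v(q,\cdot,t)$ to the fibre over $u(q,z)$ and divide by $v(q,z)$. This gives a path in $T$ starting at the identity. We let $\vartheta$ be the endpoint of its lift to $\R^b$ starting at $0$.

Admissible paths exist, and $\vartheta$ does not depend on the path. This is immediate if $A_q\cap\bar B_i$ is empty. Otherwise this set lies in $B(a,2t)$ for one of its points $a$. The paths in $B(x,1500t)$ that avoid $\bar B(a,32t)$ are admissible. All admissible paths lie in $B(x,1500t)\setminus\bar B(a,26t)$. This set is simply connected, and both $v$ and the transport are defined on it. Finally, admissibility persists under small perturbations of $q$, of $z$ and of the path, so $\vartheta$ is continuous.

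\emph{Step 5. The suspended family.}
We choose open neighbourhoods $O_i\subset P$ of the closed sets $\{q\mid i\text{ is thick}\}$. By compactness, they can be taken so small that each $q$ lies in at most $C\lambda+C_M$ of them. For each $i$, let $(\chi_i^0,\chi_i^1,\chi_i^2)$ be a partition of unity on $P$, with supports contained respectively in $\{i\text{ is free}\}$, $\{i\text{ is thin}\}$ and $O_i$. We take $\chi_i^0=1$ if $t_i\le2t_-$, and $\chi^2_i=1$ if $t_i\ge\frac12$. For $n\in\{0,1,2\}$, we set
\[
 \chi^n(q,z)=\sum_i\phi_i(z)\chi_i^n(q),\qquad S^n=\bigcup_i\operatorname{supp}\chi_i^n\times V_i.
\]
The maps $v$, $v'$ and $\vartheta$ are continuous on the compact sets $S^0$, $S^1$ and $S^0\cap S^1$ respectively. We thus obtain a continuous map $g:\{\chi^2<1\}\to Z$ by setting
\[
 g=\begin{cases}
 \psi(v)&\text{if }\chi^1=0,\\
 \psi(v')&\text{if }\chi^0=0,\\
 \Psi_\kappa\bigl(\vartheta,v,\chi^1/(\chi^0+\chi^1)\bigr)&\text{on }S^0\cap S^1.
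 \end{cases}
\]
We realize the suspension of $Z$ as $\Sigma Z=\{(a,a(1-a)y)\mid a\in[0,1],\ y\in Z\}$, and we define
\[
 \Gamma=\bigl(\chi^2,\chi^2(1-\chi^2)g\bigr):P\times W\to\Sigma Z.
\]
This map sends the bottom and the top of $W$ to the two poles. It factors through the map $(\chi^2,(1-\chi^2)g)$ into the cone on $Z$, which equals $\psi\circ v$ at the bottom and the apex at the top. The cone is contractible. Hence $\Gamma$ is homotopic to the suspension of $\psi\circ\tilde G$, through maps that send the bottom and the top to the poles.

\emph{Step 6. Counting the parameters.}
We claim that the compact set $\mathcal K=\{\Gamma_q\mid q\in P\}$, with the uniform distance, has Hausdorff dimension at most some integer $d\le C\lambda+C_M$.

We split $P$ into finitely many subsets on each of which the set $A_q$ and the three sets $J^n=\{i\mid\chi_i^n(q)>0\}$ are constant. We fix one of these subsets. Then $\Gamma_q$ vanishes outside $\bigcup_{i\in J^2}V_i$, and $\#J^2\le C\lambda+C_M$. Let $J$ be the set of the indices $l$ such that $V_l$ meets $V_i^+$ for some $i\in J^2$, so that $\#J\le C\,\#J^2$. Let $\Delta(q)$ be the list, for $l\in J$, of
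\[
 F_l(q),\qquad\chi_l^0(q),\ \chi^1_l(q),\ \chi_l^2(q),\qquad\text{and }\tilde u(q,z_l)\text{ when }(q,z_l)\in\Omega.
\]
This list lies in a manifold of dimension $d\le C\,\#J$.

By Steps 1, 4 and 5 and by \eqref{eq_v}, the value $\Gamma_q(z)$ is obtained from $\Delta(q)$ by three kinds of operations.
\begin{itemize}
\item Linear combinations, $\Pi$, transport, the action of $T$, division in the fibres, $\psi$ and $\Psi_\kappa$. These maps are smooth and are evaluated on compact sets, so they are Lipschitz there.
\item The map $(\chi^0,\chi^1)\mapsto(\chi^0+\chi^1)\,\Psi_\kappa(\vartheta,v,\chi^1/(\chi^0+\chi^1))$. It is Lipschitz by homogeneity.
\item The passage from elements of $T$ to their logarithms $\xi_l-\xi_i$ and, when $m\ge3$, $\vartheta$. These functions are uniformly continuous on the compact sets where they are used. When $q$ and $q'$ are close, the distance between their values at $q$ and $q'$ thus equals the corresponding distance in $T$.
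\end{itemize}
Consequently, if $q$ and $q'$ lie in the given subset and are close enough, then $\|\Gamma_q-\Gamma_{q'}\|_\infty$ is bounded by a multiple of the distance between $\Delta(q)$ and $\Delta(q')$. The size of this multiple plays no role. The set $\mathcal K$ is thus a finite union of Lipschitz images of subsets of manifolds of dimension at most $C\lambda+C_M$, and the claim follows.

\emph{Step 7. Conclusion.}
The covering dimension of a compact metric space does not exceed its Hausdorff dimension \cite[chapter VII]{HW}. Hence $\mathcal K$ has finite open covers of arbitrarily small mesh and of multiplicity at most $d+1$. Let $Y$ be the nerve of such a cover, and let $\pi:P\to\mathcal K\to Y$ be given by a partition of unity.

We choose an element of $\mathcal K$ in each set of the cover. We take convex combinations of these maps, and compose with a retraction of a neighbourhood of the polyhedron $\Sigma Z$ onto it. When the mesh is small, this defines a map $\Gamma':Y\times W\to\Sigma Z$ that sends the bottom and the top to the poles. Moreover $\Gamma'\circ(\pi\times\id)$ is homotopic to $\Gamma$ relative to $P\times\partial W$.

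The class $\zeta$ corresponds by suspension to a class in $\pi^{j+1}_s(\Sigma Z,\{\text{poles}\})$. Its pullback by $\Gamma'$ lies in $\pi_s^{j+1}(Y\times W,Y\times\partial W)=\pi^j_s(Y\times M)$. By Step 5, the pullback of this class by $\pi\times\id$ is $(\psi\circ\tilde G)^*\zeta$.
\end{proof}

\section{Lower bound on the widths}

\subsection{Families of bubbles}
We denote by $\Omega^m_0$ the component of the constant map in an $m$--fold loop space. The next lemma collects classical computations.

\begin{lemma}[Stably nontrivial homology classes]\label{lem_classes}
Let $m\ge2$ and $j\ge3$, and let $p>m$ be a prime. There is an integer $n\in[p,jp]$ such that the stabilization map
\[
 H_n(\Omega_0^m\Sp^j;\F_p)\to H_n(\Omega_0^mQ\Sp^j;\F_p)
\]
is nonzero.
\end{lemma}

\begin{proof}
Assume first that $m\ge j$, and take $n=2p-3+j-m$. The stable homotopy groups of spheres in positive degrees are finite. Their first $p$--torsion is a cyclic group of order $p$ in degree $2p-3$, whose generator comes from $\pi_{2p}(\Sp^3)$ \cite{Se}. Localized at $p$, the space $\Omega^m_0Q\Sp^j$ is therefore $(n-1)$--connected, and its $n$--th homotopy group is $\Z/p$, generated by a class from $\Omega_0^m\Sp^j$. The conclusion follows from the Hurewicz theorem.

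Assume now that $e=j-m>0$, so that $\Omega^mQ\Sp^j=Q\Sp^e$. The homology $H_*(Q\Sp^e;\F_p)$ is the free graded commutative algebra on the fundamental class $\iota$ and its admissible Dyer--Lashof operations of excess larger than $e$ \cite[\S I.4]{CLM}. If $e$ is even, the class $\iota^p$ is nonzero, has degree $pe$, and comes from $\Omega\Sp^{e+1}$. If $e$ is odd, the generator $Q^{(e+1)/2}\iota$ has degree $p(e+1)-1$, and comes from the top operation in $\Omega^2\Sp^{e+2}$ \cite[\S\S III.1 and III.3]{CLM}. Since $m\ge2$, both loop spaces map to $Q\Sp^e$ through $\Omega^m\Sp^j$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
We keep the notation of the previous section. Let $D_1\ne0$ be the degree of $(\psi\circ\gamma)^*\zeta$. Since $M$ is orientable, Serre's theorem gives a stable map $\Sp^m\to M_+$ of some degree $D_2\ne0$. Composition with this map defines a homomorphism
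\[
 I:\pi^j_s(P\times M)\to\pi_s^{j-m}(P)=[P,\Omega^mQ\Sp^j],
\]
which is natural in $P$.

When $k$ is large, there is a prime $p$ with
\[
 \frac k{2j}\le p\le\frac kj\qquad\text{and}\qquad p>\max(m,|D_1D_2|).
\]
By Lemma~\ref{lem_classes}, there are $n\in[p,k]$, a finite $n$--dimensional complex $P$ and a map $h:P\to\Omega^m_0\Sp^j$ whose stabilization $h_s:P\to\Omega_0^mQ\Sp^j$ is nonzero on $H_n(P;\F_p)$.

Over the ball $\mathbb B$ we have $E=\mathbb B\times\tilde N$, and the section $\tilde f$ is constant. We can assume that $\gamma$ is based at its value. Identifying $\mathbb B/\partial\mathbb B$ with $\Sp^m$, we set
\[
 \tilde G(q,x)=\begin{cases}\bigl(x,\gamma(h(q)(x))\bigr)&\text{if }x\in\mathbb B,\\ \tilde f(x)&\text{otherwise.}\end{cases}
\]
This is the lift of a $k$--parameter family $G$. Each $h(q)$ is null-homotopic, so $G$ lies in $\Hc$. The difference $(\psi\circ\tilde G)^*\zeta-(\psi\circ\tilde f)^*\zeta$ is the pullback of the class defined by $D_1h_s$ under the collapse of $M$ onto $\mathbb B/\partial\mathbb B$. Hence
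\begin{equation}\label{eq_integration}
 I\bigl((\psi\circ\tilde G)^*\zeta-(\psi\circ\tilde f)^*\zeta\bigr)=\pm D_1D_2\,h_s.
\end{equation}

Let $G'$ be homotopic to $G$, with $\Gap_{\varepsilon_0}(G'_q)\le\lambda$ for every $q$. It has a lift homotopic to $\tilde G$. By Proposition~\ref{prop_dim} and \eqref{eq_integration}, the map $D_1D_2h_s$ factors up to homotopy through a complex of dimension at most $C\lambda+C_M$. On the other hand, multiplication by $D_1D_2$ on $\Omega_0^mQ\Sp^j$ is an equivalence after localization at $p$, so $D_1D_2h_s$ is nonzero on $H_n(P;\F_p)$. Therefore
\[
 C\lambda+C_M\ge n\ge\frac k{2j},
\]
and the conclusion follows when $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The upper bound follows from Theorem~\ref{thm_upper} and Lemma~\ref{lem_compare}. The lower bound follows from Theorem~\ref{thm_lower}, Lemma~\ref{lem_compare} and the inequality $\Gap_\varepsilon\ge\Gap_{\varepsilon_0}$ for $\varepsilon\le\varepsilon_0$. The small values of $k$ are absorbed in the constant $C'$.
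\end{proof}

\section{Further problems}\label{sec_problems}

The slopes in Theorem~\ref{thm_main} do not depend on the domain. This suggests a counterpart of the Weyl law for the volume spectrum \cite{LMN}.

\begin{openproblem}
Does $\Lambda_{\En^{1,m}}(k,\Hc)/k$ converge as $k\to\infty$, to a limit that depends only on $m$ and $N$?
\end{openproblem}

Our lower bound uses large primes, at which a nonorientable domain has no fundamental class. Our upper bound uses a minimal model without generators of degree $1$.

\begin{openproblem}
Does Theorem~\ref{thm_lower} hold for nonorientable domains? Does Theorem~\ref{thm_upper} hold when $\pi_1(N)$ is finite or when $N$ is nilpotent?
\end{openproblem}

Theorem~\ref{thm_upper} bounds the level at which homology classes appear. It does not bound the level at which the superfluous classes of a sublevel set disappear, which is studied for the Lipschitz constant in \cite{BMW}.

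\begin{openproblem}
Let $N$ be simply connected. If a family $\Sp^k\times M\to N$ is homotopic to a constant and has conformal energy at most $\lambda$, can it be contracted through maps of conformal energy at most $C_M(\lambda+k+1)$?
\end{openproblem}

\begin{thebibliography}{99}

\bibitem{BMW} J. Block, F. Manin and S. Weinberger, \emph{Persistent homology of function spaces}, arXiv:2505.16907.

\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, \emph{Lifting, degree, and distributional Jacobian revisited}, Comm. Pure Appl. Math. \textbf{58} (2005), 529--551.

\bibitem{BBN} J. Bourgain, H. Brezis and H.-M. Nguyen, \emph{A new estimate for the topological degree}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005), 787--791.

\bibitem{CLM} F. R. Cohen, T. J. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Width and finite extinction time of Ricci flow}, Geom. Topol. \textbf{12} (2008), 2537--2586.

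\bibitem{DL} G. Di Matteo and T. Lamm, \emph{Energy identities, no-neck convergence and min-max constructions for $n$-harmonic maps}, arXiv:2612.37362.

\bibitem{DK} F. Duzaar and E. Kuwert, \emph{Minimization of conformally invariant energies in homotopy classes}, Calc. Var. Partial Differential Equations \textbf{6} (1998), 285--313.

\bibitem{EG} H. Edelsbrunner and D. R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. \textbf{24} (2000), 707--719.

\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Math. 205, Springer, 2001.

\bibitem{Go} T. F. Gonzalez, \emph{Clustering to minimize the maximum intercluster distance}, Theoret. Comput. Sci. \textbf{38} (1985), 293--306.

\bibitem{Gr1} M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. \textbf{13} (1978), 303--310.

\bibitem{Gr2} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progress in Math. 152, Birkh\"auser, 1999.

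\bibitem{Gr3} M. Gromov, \emph{Quantitative homotopy theory}, Prospects in mathematics (Princeton, 1996), Amer. Math. Soc., 1999, 45--49.

\bibitem{Ha} K. Hansen, \emph{Volumes of nullhomotopies in nilpotent spaces}, arXiv:2510.00159.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{Ko} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993), 73--93.

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. (2) \textbf{187} (2018), 933--961.

\bibitem{Ma} F. Manin, \emph{Plato's cave and differential forms}, Geom. Topol. \textbf{23} (2019), 3141--3202.

\bibitem{Mi} S. C. Milne, \emph{Peano curves and smoothness of functions}, Adv. Math. \textbf{35} (1980), 129--157.

\bibitem{NR} A. Nabutovsky and R. Rotman, \emph{Length of geodesics and quantitative Morse theory on loop spaces}, Geom. Funct. Anal. \textbf{23} (2013), 367--414.

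\bibitem{Ng} H.-M. Nguyen, \emph{Some new characterizations of Sobolev spaces}, J. Funct. Anal. \textbf{237} (2006), 689--720.

\bibitem{Ri} T. Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $\Sp^3$ into $\Sp^2$}, Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. (2) \textbf{113} (1981), 1--24.

\bibitem{SVS} A. Schikorra and J. Van Schaftingen, \emph{An estimate of the Hopf degree of fractional Sobolev mappings}, Proc. Amer. Math. Soc. \textbf{148} (2020), 2877--2891.

\bibitem{Se} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. (2) \textbf{58} (1953), 258--294.

\bibitem{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977), 269--331.

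\bibitem{VS} J. Van Schaftingen, \emph{Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps}, Adv. Nonlinear Anal. \textbf{9} (2020), 1214--1250.

\end{thebibliography}

\end{document}
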